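\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\orb}{\chi^{\mathrm{orb}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Curve counts in large genus and holomorphic forms on moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The polynomials that count arcs on a surface have intersection numbers on moduli spaces of curves as their top coefficients. We study their constant terms in large genus, together with those of some related counts. The constant terms of the one-boundary arc count and of the lattice count on $\Mb_{g,n}$ are asymptotic to $e^{-2\pi^2}$ times the Euler characteristic of the open moduli space. In particular, they are negative infinitely often.

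Our main result is the holomorphic counterpart of this statement:
\[
\chi(\Mb_g,\OO)=(-1)^{g-1}(2g)!\,\bigl(\tfrac{5}{36}+o(1)\bigr)^{2g}.
\]
Thus $\Mb_g$ carries nonzero holomorphic forms of positive degree for all large $g$, and their number grows faster than any exponential. We deduce that the Chow group of zero-cycles on $\Mb_{g,n}$ has infinite rank for all but finitely many $(g,n)$ with $g\geq1$, as speculated by Pandharipande and Schmitt. We also find the growth in $g$ of spaces of Teichm\"uller modular forms of fixed weight.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Summary and motivation}

Do, Koyama and Mathews \cite{DKM} counted systems of disjoint arcs on a surface of genus $g$ with $n$ boundary components. Once boundary-parallel arcs are discarded, their counts are governed by quasi-polynomials $\widehat N_{g,n}$ in the numbers of endpoints. These obey a recursion on the topology of the surface, and their top coefficients are the intersection numbers of $\psi$-classes on $\Mb_{g,n}$. One would like to know what else a count of this kind can see of the moduli space.

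Three close relatives suggest looking at the constant term. Each is a quasi-polynomial whose leading terms are given by the same intersection numbers. The first is Norbury's lattice count $\mathfrak N_{g,n}$, whose constant term is the orbifold Euler characteristic $\orb(\M_{g,n})$ \cite{Nor}. The second is the lattice count $\overline N_{g,n}$ of Do and Norbury, whose constant term is $\orb(\Mb_{g,n})$ \cite{DN}. The third is the Hilbert function $\chi(\Mb_{g,n},L_1^{d_1}\otimes\cdots\otimes L_n^{d_n})$ of the cotangent lines, whose constant term is
\[
\chi(\Mb_{g,n},\OO)=\sum_p(-1)^p\dim H^0(\Mb_{g,n},\Omega^p).
\]
Much less is known about this last number. Although $\Mb_g$ is of general type for large $g$ \cite{HM}, to our knowledge no nonzero holomorphic form of positive degree was known on $\Mb_g$ for any $g$.

We show that a single mechanism controls these numbers in large genus. Each is, exactly or up to a small error, a sum over stable graphs. The graphs with one vertex dominate, and their loops sum to an exponential, which cannot vanish. In outline, this gives the following.
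\begin{itemize}
\item The constant terms of the curve counts grow like the Euler characteristic of $\M_{g,n}$, and they alternate in sign.
\item The holomorphic Euler characteristic of $\Mb_g$ grows at an explicit factorial rate.
\item With finitely many exceptions, every $\Mb_{g,n}$ with $g\geq 1$ carries holomorphic forms of positive degree.
\end{itemize}

\subsection{Constant terms of curve counts}

Let $N_{g,1}(b)$ be the number of systems of disjoint arcs, none boundary-parallel, joining $b$ given points on the boundary of a one-holed surface of genus $g\geq1$. Systems are counted up to homeomorphisms fixing the boundary pointwise. For even $b>0$, the quotient $\widehat N_{g,1}(b)=N_{g,1}(b)/b$ is a polynomial in $b$ \cite{DKM}. Let $\widehat c_g$ be its constant term; for instance $\widehat c_1=\frac5{12}$.

\begin{thm}\label{thm:constant}
As $g\to\infty$ with $n\geq 0$ fixed,
\[
\widehat c_g\sim e^{-2\pi^2}\orb(\M_{g,1}),\qquad \orb(\Mb_{g,n})\sim e^{-2\pi^2}\orb(\M_{g,n}).
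\]
Hence $\widehat N_{g,1}$ has a negative coefficient for all large odd $g$, and $\overline N_{g,n}$ has a negative coefficient for all large $g\equiv n\pmod 2$.
\end{thm}

The coefficients of $\overline N_{g,n}$ are non-negative in the tabulated cases, and it was asked whether this always holds \cite{DN,CDM}. The answer is no. Theorem \ref{thm:constant} is elementary, and serves as a model for what follows.

\subsection{Holomorphic Euler characteristics}

\begin{thm}\label{thm:main}
As $g\to\infty$,
\[
\chi(\Mb_g,\OO)=(-1)^{g-1}\,(2g)!\,\Bigl(\frac5{36}+o(1)\Bigr)^{2g}.
\]
\end{thm}

We prove a finer statement for a family of line bundles. Write $K$ for the canonical bundle of the stack $\Mb_g$, and $\lambda$ for the determinant of the Hodge bundle. Fix an integer $m\geq0$, and define $\mu$, $\theta\in(0,1)$, $\eta$ and $\rho_m$ by
\begin{equation}\label{eq:parameters}
\mu=\frac{1+2m}{24},\qquad \theta+\theta^{-1}=2+4\mu,\qquad \eta=2\pi^2\theta,\qquad
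\rho_m=\frac{1-\theta^2}{4\sqrt{2\theta}\,\sin\pi\theta}.
\end{equation}
With $B_k$ and $B_k(x)$ the Bernoulli numbers and polynomials, put
\begin{equation}\label{eq:Theta}
\Theta=\exp\Bigl((\tfrac12+\mu)\kappa_1-\sum_{k\geq1}\frac{B_{2k}}{2k\,(2k)!}\,\kappa_{2k}\Bigr),\qquad
V_{g,n}=\int_{\Mb_{g,n}}\Theta,\qquad V_g=V_{g,0}.
\end{equation}

\begin{thm}\label{thm:general}
The numbers $V_g$ are positive, and $V_g/(4g^2V_{g-1})\to\rho_m^2$ as $g\to\infty$. Moreover,
\[
\lim_{g\to\infty}\frac{\chi(\Mb_g,K\otimes\lambda^m)}{V_g}=c_m,\qquad\text{where}\quad
c_m=\exp\Bigl(\sum_{j\geq1}\frac{(-1)^{j-1}B_j(\mu)\,(8\eta)^j}{2j\,(2j)!}\Bigr)>0.
\]
\end{thm}

When $m=0$ we have $\theta=\frac23$ and $\rho_0=\frac5{36}$. Theorem \ref{thm:main} then follows by Serre duality.

\subsection{Holomorphic forms, zero-cycles and modular forms}

Write $h^{p,0}$ for the dimension of the space of holomorphic $p$-forms.

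\begin{thm}\label{thm:forms}
As $g\to\infty$,
\[
\sum_{\substack{p>0\\ p\equiv g-1\ (\mathrm{mod}\ 2)}}h^{p,0}(\Mb_g)\ \geq\ (2g)!\,\Bigl(\frac5{36}-o(1)\Bigr)^{2g}.
\]
\end{thm}

The next result confirms a speculation of Pandharipande and Schmitt \cite{PS}.

\begin{thm}\label{thm:cycles}
For all but finitely many $(g,n)$ with $g\geq1$, the space $\Mb_{g,n}$ carries a nonzero holomorphic form of positive degree, and its Chow group of zero-cycles over $\mathbb C$ has infinite rank.
\end{thm}

Sections of $\lambda^k$ on $\Mb_g$ are called Teichm\"uller modular forms of weight $k$. Let $\delta$ denote the boundary divisor.

\begin{thm}\label{thm:modular}
For fixed $k\geq14$, as $g\to\infty$,
\[
\dim H^0\bigl(\Mb_g,\lambda^k(-2\delta)\bigr)=(2g)!\,\bigl(\rho_{k-13}+o(1)\bigr)^{2g}.
\]
\end{thm}

By contrast, for $g>2k$ the Siegel modular forms of weight $k$ are spanned by theta series of the finitely many even unimodular lattices of rank $2k$ \cite{Fre}. So in large genus very few Teichm\"uller modular forms of a given weight $k\geq 14$ come from Siegel modular forms.

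We do not give a numerical bound on the exceptional genera. Nor do we determine the degrees $p$ in which the forms of theorem \ref{thm:forms} occur.

\subsection{Earlier work}

Holomorphic forms have been found on moduli spaces of small genus with many marked points, the first on $\Mb_{1,11}$; see \cite{PS}. Recent work treats one small cohomological degree or weight at a time, in all genera \cite{CLP,PW}, and is surveyed in \cite{Lar}. Here we take an alternating sum over all degrees. The Euler characteristic of $\M_{g,n}$ is due to Harer and Zagier \cite{HZ}, and Bini and Harer \cite{BH} expressed that of $\Mb_{g,n}$ as a sum over graphs.

The class $\Theta$ and its relation to the Todd class appear in the physics literature. Eberhardt \cite{Eb} studied Riemann--Roch on $\Mb_{g,n}$ in connection with three-dimensional gravity. The $V_{g,n}$ are the quantum volumes of the Virasoro minimal string of Collier, Eberhardt, M\"uhlmann and Rodriguez \cite{CEMR}, at central charge $26+2m$. That paper finds their topological recursion, and predicts their growth by an instanton calculation. We prove the estimates that we need by adapting the method of Mirzakhani and Zograf for Weil--Petersson volumes \cite{Mir,MZ}.

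The dominance of one-vertex graphs is familiar from Aggarwal's work on Masur--Veech volumes \cite{Agg}, and lemma \ref{lem:tame} is in the spirit of the factorial bounds of \cite{BEG}. The main new step is to pass from $V_g$ to a true Euler characteristic of sheaves. This requires control of all boundary strata, and of all curves with automorphisms.

\subsection{Structure of paper}

Section \ref{sec:graphs} contains two estimates for sums over graphs, and section \ref{sec:constant} uses the first to prove theorem \ref{thm:constant}. In section \ref{sec:RR} we split $\chi(\Mb_g,K\otimes\lambda^m)$ into a main term and a contribution from automorphisms. Section \ref{sec:volumes} finds the asymptotics of the main term. Section \ref{sec:automorphisms} shows that the other contribution is negligible, which proves theorems \ref{thm:main} and \ref{thm:general}. The applications are in section \ref{sec:applications}.

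\section{Sums over graphs}\label{sec:graphs}

\subsection{Conventions}

All moduli spaces are stacks over $\mathbb C$. The \emph{complexity} of $(g,n)$ is $s=2g-2+n$, and $(g,n)$ is \emph{stable} if $s>0$. We use the $\kappa$-classes of Arbarello and Cornalba \cite{AC}, which restrict additively to boundary strata. A stable graph $\Gamma$ has a gluing map $\xi_\Gamma$, and $E$ always denotes the number of edges of a graph.

The letter $C$ denotes a positive constant which may change from line to line. It depends only on $m$ and on any other data declared to be fixed. We write $a\asymp b$ if $a\leq Cb$ and $b\leq Ca$.

\begin{defn}
A \emph{weighted graph} is a finite connected graph, possibly with loops and multiple edges, with an integer weight $s_v\geq1$ at each vertex, such that each valence satisfies $n_v\leq s_v+2$. A sequence $U_1,U_2,\ldots$ of positive numbers is \emph{factorial} if $U_{s+1}/(sU_s)$ has a finite positive limit.
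\end{defn}

A stable graph becomes a weighted graph when we forget its legs and weight each vertex by its complexity.

We count graphs with $k$ vertices, weighted by $1/|\Aut|$, by ordering the vertices and pairing the half-edges. Each ordered list of vertex data, with valences $n_v$, then contributes at most
\begin{equation}\label{eq:count}
\frac1{k!}\,\frac{(2E-1)!!}{\prod_v n_v!}.
\end{equation}

\subsection{One vertex dominates}

\begin{lem}\label{lem:graphs}
Fix a factorial sequence $U$ and a constant $\Lambda\geq1$. As $s\to\infty$,
\[
\sum_G\frac{\Lambda^{E}}{|\Aut G|}\prod_vU_{s_v}=O(s^{-1/2}U_s),
\]
where $G$ runs over weighted graphs of total weight $s$ with at least two vertices.
\end{lem}

Any factor exponential in the number of vertices or half-edges can be absorbed into $\Lambda$. So can the number of ways to attach a fixed number of legs.

\begin{proof}
Fix the number $k\geq2$ of vertices and an ordered list of weights. Put $x_v=\sqrt{s_v/s}+1/\sqrt k$. The Cauchy--Schwarz inequality gives $(\sum x_v)^2\leq4k$, and $n_v\leq s_v+2$ gives $x_v^{n_v}\geq k^{-1}(s_v/s)^{s_v/2}$. By the multinomial theorem,
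\[
\sum_{(n_v)}\Lambda^E(2E-1)!!\prod_v\frac{x_v^{n_v}}{n_v!}=\exp\Bigl(\frac\Lambda2\bigl(\textstyle\sum x_v\bigr)^2\Bigr)\leq e^{2\Lambda k}.
\]
Using \eqref{eq:count} and $k^k\leq e^kk!$, our list of weights contributes at most
\begin{equation}\label{eq:list}
C^k\prod_vU_{s_v}\,(s/s_v)^{s_v/2}.
\end{equation}

Write $U_s=s!\,\rho^su_s$ with $u_{s+1}/u_s\to1$. Then $u_a\leq C(3/2)^{|a-b|/4}u_b$ for all $a$ and $b$. At the cost of a factor $k$, assume that $s_1$ is the largest weight. We have
\[
\frac{s_1!}{s!}\leq\Bigl(\frac{s_1}s\Bigr)^{s_1}\Bigl(\frac es\Bigr)^{s-s_1},\qquad s_v!\leq e\sqrt{s_v}\,\Bigl(\frac{s_v}e\Bigr)^{s_v}.
\]
Hence \eqref{eq:list} is at most $C^kU_s\prod_{v\geq2}\sqrt{s_v}\,(3s_v/2s)^{s_v/2}$. For $v\geq 2$ we have $s_v\leq s/2$, and
\[
\sum_{1\leq a\leq s/2}\sqrt a\,(3a/2s)^{a/2}=O(s^{-1/2}).
\]
So the whole sum is at most $U_s\sum_{k\geq2}(Cs^{-1/2})^{k-1}$.
\end{proof}

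\subsection{A bound with many legs}

\begin{lem}\label{lem:crude}
For all stable $(h,t)$, summing over the stable graphs of genus $h$ with $t$ labelled legs,
\[
\sum_\Gamma\frac1{|\Aut\Gamma|}\prod_vs_v!\leq C^{2h+t}(2h+t)!.
\]
\end{lem}

\begin{proof}
Suppose there are $k$ vertices, where vertex $v$ has genus $h_v$, carries $t_v$ legs and has $n_v$ other half-edges. There are at most $C^{2h+t}$ ordered lists of such data. For each list, the legs can be placed in $t!/\prod t_v!$ ways. Let $b=E-k+1$ be the first Betti number. Then
\[
\frac{s_v!}{n_v!\,t_v!}\leq3^{s_v+2}(2h_v)!,\qquad \frac{(2E-1)!!}{k!}\leq4^Eb!.
\]
By \eqref{eq:count}, the list contributes at most $C^{2h+t}\,b!\,t!\prod(2h_v)!$. Since $b+\sum h_v=h$, the result follows.
\end{proof}

\section{Constant terms of curve counts}\label{sec:constant}

\subsection{Arc diagrams and stable graphs}

We use two properties of Norbury's count $\mathfrak N_{h,n}$, restricted to even arguments. First, it is a polynomial with constant term $\orb(\M_{h,n})$ \cite{Nor}. Second, for $b>0$ the value $\mathfrak N_{h,1+k}(b,0,\ldots,0)$ counts ribbon graphs of genus $h$ with one face, of length $b$, and with $k$ distinct labelled vertices. Here every univalent vertex must be labelled, and graphs are weighted by $1/|\Aut|$ \cite{DN}.

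\begin{lem}\label{lem:arcs}
For $g\geq1$,
\[
\widehat c_g=\sum_\Gamma\frac{\orb(\M_{h,1+k})}{|\Aut\Gamma|}.
\]
The sum is over stable graphs of genus $g$ with one leg, in which every edge meets the vertex carrying the leg, and $(h,1+k)$ is the type of that vertex.
\end{lem}

\begin{proof}
Take an arc system with $b>0$ endpoints, and a neighbourhood of the union of the arcs and the boundary. Cap off the new boundary circles of this neighbourhood with discs. The graph dual to the arcs is then a ribbon graph with one face, of length $b$, and with one vertex for each cap.

Mark the vertices whose circles do not bound a disc region of the arc system. There is no boundary-parallel arc precisely when every univalent vertex is marked. The regions that are not discs are recorded by a stable graph $\Gamma$ as in the statement. Each annulus gives a loop at the vertex carrying the leg, and each other region gives a further vertex.

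The ribbon graph, its marked vertices and their grouping into regions determine the arc system, up to the choice of a first endpoint. Therefore
\[
\widehat N_{g,1}(b)=\sum_\Gamma\frac{\mathfrak N_{h,1+k}(b,0,\ldots,0)}{|\Aut\Gamma|}
\]
for even $b>0$. Now take constant terms.
\end{proof}

For example, $\widehat c_1=-\frac1{12}+\frac12=\frac5{12}$.

\subsection{Asymptotics}

\begin{proof}[Proof of theorem \ref{thm:constant}]
The Harer--Zagier formula \cite{HZ} reads
\[
\orb(\M_{g,n})=(-1)^{g-1+n}(s-1)!\,\frac{2(2g-1)\zeta(2g)}{(2\pi)^{2g}}\quad(g\geq1),
\]
and $|\orb(\M_{0,n})|=(s-1)!$. Take $U_s=s!/(2\pi)^s$. Then $|\orb(\M_{g,n})|\leq C^{n+1}U_s$ for all stable $(g,n)$, and $|\orb(\M_{g,n})|\asymp U_s$ for fixed $n$.

Stratifying $\Mb_{g,n}$ gives $\orb(\Mb_{g,n})=\sum_\Gamma|\Aut\Gamma|^{-1}\prod_v\orb(\M_{g_v,n_v})$. By lemma \ref{lem:graphs}, the graphs with at least two vertices contribute $o(U_s)$, both here and in lemma \ref{lem:arcs}. The graph with one vertex and $j$ loops contributes $\orb(\M_{g-j,n+2j})/(2^jj!)$, and
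\[
\frac{\orb(\M_{g-j,n+2j})}{\orb(\M_{g,n})}\longrightarrow(-4\pi^2)^j.
\]
These ratios are bounded by $C^{j+1}$, so we may sum the limits. This gives the factor $e^{-2\pi^2}$. The statements about signs follow from the Harer--Zagier formula.
\end{proof}

\section{Riemann--Roch on the moduli space}\label{sec:RR}

\subsection{The two contributions}

Let $W$ be a vector bundle with a fibrewise automorphism of finite order. Define $\QQ(W)$ as a product over the Chern roots $x$ of its eigenbundles. A root of the $\zeta$-eigenbundle contributes
\[
Q_1(x)=\frac x{1-e^{-x}}\quad\text{if }\zeta=1,\qquad Q_\zeta(x)=\frac1{1-\zeta^{-1}e^{-x}}\quad\text{if }\zeta\neq1.
\]
This class is multiplicative. Suppose the automorphism cyclically permutes $\ell$ lines with Chern class $x$, and its $\ell$th power acts by $\zeta$. Then these lines together contribute
\begin{equation}\label{eq:induced}
\frac x{1-e^{-\ell x}}\quad\text{if }\zeta=1,\qquad\frac1{1-\zeta^{-1}e^{-\ell x}}\quad\text{if }\zeta\neq1.
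\end{equation}

Let $I\Mb_g$ be the inertia stack, which parametrises stable curves with an automorphism. Let $\Omega$ be the cotangent bundle of $\Mb_g$, pulled back to $I\Mb_g$. The Riemann--Roch theorem for stacks \cite{Kaw,Toen} gives
\[
\chi(\Mb_g,K\otimes\lambda^m)=\int_{I\Mb_g}\varepsilon\,e^{m\lambda}\QQ(\Omega),
\]
where $\varepsilon$ is locally constant, has modulus one, and equals $1$ where the automorphism is trivial. Indeed, a root of $\Omega$ contributes $x/(e^x-1)$ or $1/(1-\zeta e^x)$ to the usual integrand, and the bundle $K$ multiplies this by $\zeta e^x$. We write
\begin{equation}\label{eq:split}
\chi(\Mb_g,K\otimes\lambda^m)=I_g+T_g,\qquad I_g=\int_{\Mb_g}e^{m\lambda}\Td(\Omega),
\end{equation}
so that $T_g$ is the contribution of the nontrivial automorphisms.

\subsection{The Todd class}

We recall Chiodo's formula \cite{Chi}; see also \cite{JPPZ}. Consider the stack of $N$th roots $L$ of $\omega_{\log}^{c}(-\sum a_iP_i)$ on twisted curves of genus $h$ with marked points $P_1,\ldots,P_t$. When nonempty, it is smooth and has degree $N^{2h-1}$ over $\Mb_{h,t}$, and it is ramified to order $N$ along each branch of the boundary. For $k\geq1$,
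\begin{multline}\label{eq:Chiodo}
(k+1)!\,\ch_k(R\pi_*L)=B_{k+1}\Bigl(\frac cN\Bigr)\kappa_k-\sum_iB_{k+1}\Bigl(\frac{a_i}N\Bigr)\psi_i^k\\
+\frac N2\sum_{q=0}^{N-1}B_{k+1}\Bigl(\frac qN\Bigr)\iota_{q*}\sum_{a+b=k-1}\psi^a(-\psi')^b.
\end{multline}
Here $\iota_q$ parametrises curves with a distinguished branch of a node at which $L$ has index $q$. All $\kappa$- and $\psi$-classes come from the underlying stable curve. The case $N=1$ is Mumford's calculation.

We also use the standard expansion of the exponential of a boundary class, as in \cite{JPPZ}. Let $\iota$ be the normalisation map of the boundary of $\Mb_{h,t}$, whose normal bundle has class $-\psi-\psi'$. For a symmetric series $\phi(\psi,\psi')$,
\begin{equation}\label{eq:exp}
\exp(\iota_*\phi)=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\prod_e\frac{\exp(-(\psi+\psi')\phi)-1}{-(\psi+\psi')}.
\end{equation}

\begin{prop}\label{prop:Todd}
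On $\Mb_{g,n}$,
\[
e^{m\lambda}\Td(\Omega)=e^{-\mu\sum\psi_i}\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\Bigl(\prod_v\Theta\prod_eF(\psi,\psi')\Bigr),
\]
where
\[
F(\psi,\psi')=\sum_{j\geq1}\frac{B_j(\mu)}{j!}(-\psi-\psi')^{j-1}.
\]
\end{prop}

\begin{proof}
We use the residue sequence
\begin{equation}\label{eq:residue}
0\longrightarrow\Omega\longrightarrow\Omega^{\log}\longrightarrow\iota_*\OO\longrightarrow0,\qquad \Omega^{\log}=\pi_*\bigl(\omega_{\log}^2(-\textstyle\sum P_i)\bigr).
\end{equation}
Formula \eqref{eq:Chiodo} with $N=1$ gives
\[
\ch_1(\Omega^{\log})=\frac{13\kappa_1-\sum\psi_i+\delta}{12},\qquad \ch_{2k}(\Omega^{\log})=\frac{\kappa_{2k}}{(2k)!},\qquad\lambda=\frac{\kappa_1-\sum\psi_i+\delta}{12}.
\]
For the second formula, note that $B_{2k+1}(0)=B_{2k+1}(1)=0$ and $B_{2k+1}(2)=2k+1$ when $k\geq 1$. Since $\log\Td=\frac12\ch_1-\sum\frac{B_{2k}}{2k}\ch_{2k}$, we obtain
\[
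e^{m\lambda}\Td(\Omega^{\log})=\Theta\,e^{-\mu\sum\psi_i}\,e^{\mu\delta}.
\]
A boundary branch $\Delta$ contributes $\Delta/(e^\Delta-1)$ to $\Td(\iota_*\OO)^{-1}$. So the whole boundary factor is $\exp\bigl(\iota_*(x^{-1}\log f(x))\bigr)$, where $x=-\psi-\psi'$ and
\[
f(x)=\frac{xe^{\mu x}}{e^x-1}=\sum_{j\geq0}B_j(\mu)\frac{x^j}{j!}.
\]
Now apply \eqref{eq:exp}.
\end{proof}

As a check, on $\Mb_{0,4}$ with $m=0$ the proposition gives $\frac{13}{24}-\frac4{24}-\frac{33}{24}=-1$, which is $\chi(\mathbb P^1,K)$.

\section{Volumes in large genus}\label{sec:volumes}

\subsection{Recursions}

For $\dd=(d_1,\ldots,d_n)$, define
\[
[\dd]_g=\prod_i\frac{(2d_i+1)!!}{\eta^{d_i}}\int_{\Mb_{g,n}}\Theta\,\psi_1^{d_1}\cdots\psi_n^{d_n}.
\]
We take this to be zero if $(g,n)$ is unstable or some $d_i$ is negative. Thus $V_{g,n}=[0^n]_g$.

Inserting $\exp(\sum b_k\kappa_k)$ into the Witten--Kontsevich potential amounts to the shift $t_k\mapsto t_k-\sigma_k$ for $k\geq2$, where $\sum_{k\geq1}\sigma_ku^k=u\exp(-\sum b_ku^k)$ \cite{MaZ,LX}. For the class $\Theta$,
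\[
\sum_{k\geq1}\sigma_ku^k=u\,e^{-(1/2+\mu)u}\,\frac{\sinh(u/2)}{u/2}=e^{-\mu u}-e^{-(1+\mu)u}.
\]
By \eqref{eq:parameters}, $2\mu\eta=\pi^2(1-\theta)^2$ and $2(1+\mu)\eta=\pi^2(1+\theta)^2$. Hence
\begin{equation}\label{eq:sine}
\sum_{k\geq1}\frac{\sigma_k\eta^kx^{2k}}{(2k-1)!!}=\cos\pi(1-\theta)x-\cos\pi(1+\theta)x=2\sin\pi x\,\sin\pi\theta x.
\end{equation}

After this shift, the Virasoro constraints \cite{DVV,Kon} become
\begin{equation}\label{eq:Virasoro}
\sum_{k\geq1}\frac{\sigma_k\eta^{k-1}}{(2k-1)!!}\,[d+k-1,\dd]_g=r_g(d;\dd),
\end{equation}
where
\begin{multline*}
r_g(d;\dd)=\frac1\eta\sum_{j=1}^n(2d_j+1)\,[d+d_j-1,\dd\setminus d_j]_g\\
+\frac1{2\eta^2}\sum_{a+b=d-2}\Bigl([a,b,\dd]_{g-1}+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=\{1,\ldots,n\}}}[a,\dd_I]_{g_1}[b,\dd_J]_{g_2}\Bigr).
\end{multline*}
The two exceptions are the initial values $r_0(0;0,0)=1$ and $r_1(1;\emptyset)=1/(8\eta)$. The dilaton equation and the first KdV equation become
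\begin{align}
(2g-2+n)V_{g,n}&=\sum_{k\geq1}D_k\,[k,0^n]_g,\qquad D_k=\frac{\sigma_k\eta^k}{(2k+1)!!},\label{eq:dilaton}\\
4\eta\,[1,0^{n+1}]_g&=V_{g-1,n+4}+6\sum_{g_1+g_2=g}\sum_{j=0}^n\binom njV_{g_1,j+2}V_{g_2,n-j+2}.\label{eq:KdV}
\end{align}

To invert \eqref{eq:Virasoro}, put
\[
A(x^2)=\sum_{L\geq0}a_Lx^{2L}=\frac{\eta x^2}{2\sin\pi x\,\sin\pi\theta x}=\prod_{j\geq1}\frac1{(1-x^2/j^2)(1-\theta^2x^2/j^2)}.
\]
Then
\begin{equation}\label{eq:recursion}
[d,\dd]_g=\sum_{L\geq0}a_L\,r_g(d+L;\dd).
\end{equation}
Since $\theta<1$, the series $(1-w)A(w)$ has positive coefficients and radius of convergence greater than one. So $a_L$ increases from $a_0=1$ to a finite limit, and $\sum_LL(a_L-a_{L-1})<\infty$.

\subsection{Uniform bounds}

\begin{lem}\label{lem:uniform}
Uniformly over all stable $(g,n)$, we have $V_{g,n}>0$ and
\[
0\leq[\dd]_g\leq V_{g,n},\qquad V_{g,n+1}\asymp(2g-2+n)V_{g,n}.
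\]
Moreover, the right side of \eqref{eq:KdV} is at most $4\eta V_{g,n+2}$.
\end{lem}

\begin{proof}
By induction on complexity, \eqref{eq:recursion} shows that all brackets and all $r_g$ are non-negative. With $a_{-1}=0$, it also gives
\begin{equation}\label{eq:difference}
[d,\dd]_g-[d+1,\dd]_g=\sum_{L\geq0}(a_L-a_{L-1})\,r_g(d+L;\dd)\geq0.
\end{equation}
By symmetry the brackets are non-increasing in each argument. This proves $[\dd]_g\leq V_{g,n}$, and with it the last assertion.

Let $D(w)=\sum D_kw^k$. Integrating \eqref{eq:sine} gives
\[
D(x^2)=\frac{2(\theta\sin\pi x\cos\pi\theta x-\cos\pi x\sin\pi\theta x)}{\pi(1-\theta^2)x},\qquad D(1)=\frac{2\sin\pi\theta}{\pi(1-\theta^2)}.
\]
Hence
\[
D(x^2)A(x^2)=\frac{2\theta}{1-\theta^2}(\pi\theta x\cot\pi\theta x-\pi x\cot\pi x)=\sum_{j\geq1}p_jx^{2j},\qquad p_j=\frac{4\theta(1-\theta^{2j})\zeta(2j)}{1-\theta^2}.
\]
For stable $(g,n)$ we have $r_g(0;0^n)=0$. So \eqref{eq:dilaton} and \eqref{eq:recursion} give
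\[
(2g-2+n)V_{g,n}=\sum_{j\geq1}p_j\,r_g(j;0^n),\qquad V_{g,n+1}=\sum_{j\geq1}a_j\,r_g(j;0^n).
\]
As $p_j\asymp1\asymp a_j$, the two quantities are comparable. Finally, positivity follows from $V_{0,3}=1$, this comparison, and the inequality $V_{g-1,4}\leq4\eta V_{g,2}$.
\end{proof}

In particular $V_{g-1}\leq Cg^{-2}V_g$. So for fixed $a,n\geq0$,
\begin{equation}\label{eq:orders}
V_{g,n}\asymp g^nV_g,\qquad V_{g-a,n}=O(g^{n-2a}V_g).
\end{equation}

\subsection{Limits of ratios}

\begin{prop}\label{prop:ratios}
As $g\to\infty$ with $n$ and $\dd$ fixed,
\[
\frac{[\dd]_g}{V_{g,n}}\to1,\qquad\frac{V_{g,n+1}}{2gV_{g,n}}\to\frac1{D(1)},\qquad\frac{V_g}{4g^2V_{g-1}}\to\rho_m^2.
\]
\end{prop}

\begin{proof}
For the first limit, it suffices to show that \eqref{eq:difference} is $o(V_{g,n+1})$. By lemma \ref{lem:uniform}, it is at most
\[
C\,(V_{g,n}+V_{g-1,n+2}+S),\qquad S=\sum V_{g_1,|I|+1}V_{g_2,|J|+1},
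\]
with the range of summation in \eqref{eq:Virasoro}. The first two terms are $O(V_{g,n+1}/g)$ by \eqref{eq:orders}.

Let $s_1$ and $s_2$ be the complexities of the two factors in a term of $S$, and fix a number $M$. The terms with $\min(s_1,s_2)<M$ are boundedly many, and each is $o(V_{g,n+1})$ by \eqref{eq:orders}. In the other terms we add a marked point to each factor. By lemma \ref{lem:uniform}, these terms sum to at most
\[
\frac C{Mg}\sum V_{g_1,|I|+2}V_{g_2,|J|+2}\leq\frac C{Mg}V_{g,n+2}\leq\frac CMV_{g,n+1}.
\]
Letting $M\to\infty$ proves the first limit. The second follows from \eqref{eq:dilaton} by dominated convergence.

For the third limit, put $y_g=V_{g,2}/(2g)!$ and note that $\rho_m=1/(2\sqrt\eta\,D(1))$. Using the first two limits, equation \eqref{eq:KdV} with $n=0$ becomes
\begin{equation}\label{eq:y}
y_g=(\rho_m^2+o(1))\,y_{g-1}+\Bigl(\frac3{2\eta}+o(1)\Bigr)\sum_{h=1}^{g-1}\binom{2g}{2h}^{-1}y_hy_{g-h}.
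\end{equation}
We must show that the sum is $o(y_g)$.

Dropping the sum shows that $y_{g-1}\leq Cy_g$ and $\liminf y_g^{1/g}\geq\rho_m^2$. Dropping the binomial coefficients and comparing with the Catalan recursion shows that $y_g\leq C^g$. Thus $R=\limsup y_g^{1/g}$ is finite, and the $h$th term of the sum is at most $(Ch/g)^{2h}y_g$.

Choose a small $\epsilon_0>0$. By this last bound and symmetry, the terms with $\min(h,g-h)\leq\epsilon_0g$ contribute $O(y_g/g^2)$. In the remaining terms the binomial coefficient is at least $4^{\epsilon_0g}$, so together they contribute at most $(4^{-\epsilon_0}R+o(1))^g$. Now \eqref{eq:y} yields $R\leq\max(\rho_m^2,4^{-\epsilon_0}R)$, whence $R=\rho_m^2$. Therefore $y_g^{1/g}\to R$, and the remaining terms are exponentially smaller than $y_g$. It follows that $y_g/y_{g-1}\to\rho_m^2$, and the second limit converts this into the third.
\end{proof}

From now on, let $U_1=1$, and for $g\geq2$ let $U_{2g-2}=V_g$ and $U_{2g-1}=2g\rho_mV_g$. This sequence is factorial by proposition \ref{prop:ratios}.

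For $n\leq3$ we have $V_{g,n}\asymp U_s$. For $n\geq4$ we have $V_{g,n}\leq4\eta V_{g+1,n-2}$, which leaves the complexity unchanged. Hence for all stable $(g,n)$,
\begin{equation}\label{eq:VU}
V_{g,n}\leq C^{n+1}U_s,\qquad 0\leq\int_{\Mb_{g,n}}\Theta\prod\psi_i^{d_i}\leq V_{g,n}\prod\frac{\eta^{d_i}}{d_i!}.
\end{equation}
When $\sum d_i=3g-3+n$ the class $\Theta$ plays no role, so we also obtain
\begin{equation}\label{eq:psi}
\int_{\Mb_{g,n}}\prod\psi_i^{d_i}\leq\frac{C^s\,s!}{\prod d_i!}.
\end{equation}

\subsection{The main term}

Write $F=\sum F_{ab}\psi^a\psi'^b$; then $|F_{ab}|\leq C^{a+b+1}$. Proposition \ref{prop:Todd} and \eqref{eq:VU} give
\begin{equation}\label{eq:identity}
\Bigl|\int_{\Mb_{g,n}}e^{m\lambda}\Td(\Omega)\prod\psi_i^{a_i}\Bigr|\leq C^n\prod_i\frac{\eta^{a_i}}{a_i!}\sum_\Gamma\frac{C^E}{|\Aut\Gamma|}\prod_vV_{g_v,n_v},
\end{equation}
and the bound holds graph by graph.

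\begin{prop}\label{prop:mainterm}
As $g\to\infty$, we have $I_g/V_g\to c_m$.
\end{prop}

\begin{proof}
By \eqref{eq:identity}, \eqref{eq:VU} and lemma \ref{lem:graphs}, the graphs with at least two vertices contribute $o(V_g)$. The graph with one vertex and $j$ loops contributes at most $C^{j+1}V_g/j!$, so we may take the limit for each $j$ separately.

Proposition \ref{prop:ratios} gives $V_{g-j,2j}/V_g\to(\rho_mD(1))^{-2j}=(4\eta)^j$. By its first limit and dominated convergence, the contribution of this graph, divided by $V_g$, tends to
\[
\frac{(4\eta W)^j}{2^jj!},\qquad\text{where}\quad W=\sum_{a,b\geq0}\frac{F_{ab}\,\eta^{a+b}}{(2a+1)!!\,(2b+1)!!}.
\]
Thus $I_g/V_g\to e^{2\eta W}$. Finally,
\[
\sum_{a+b=j-1}\binom{j-1}a\frac1{(2a+1)!!\,(2b+1)!!}=\frac{(j-1)!\,2^{3j-2}}{(2j)!},
\]
which shows that $2\eta W=\log c_m$.
\end{proof}

\section{Curves with automorphisms}\label{sec:automorphisms}

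We now prove that $T_g=o(V_g)$. The idea is to cut a curve with an automorphism into pieces. A piece on which the automorphism acts nontrivially covers a curve of at most half its complexity, and this makes its contribution small.

\subsection{Decomposing a curve with an automorphism}

Let $X$ be a stable curve with an automorphism $\varphi$. Consider an orbit of nodes, of length $\ell$, and let $\zeta$ be the scalar by which $\varphi^\ell$ acts on the smoothing parameter of one of them. The orbit can be smoothed equivariantly if and only if $\zeta=1$. So at the generic point of a component of $I\Mb_g$, every orbit of nodes has $\zeta\neq1$.

At such a point, normalise $X$ and mark the branches of the nodes.

\begin{defn}
A \emph{piece} is a $\varphi$-orbit of components of the normalisation, with its marked points. Its \emph{order} is the order $N$ of $\varphi$ on it. Its \emph{weight} $s$ is the sum of the complexities of its components.
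\end{defn}

A piece is a $\mathbb Z/N$-cover, possibly disconnected, of a connected curve of some genus $h$. This quotient curve has \emph{special points} of three kinds:
\begin{enumerate}
\item images of branches of nodes whose two branches lie in different orbits;
\item images of branches of nodes whose two branches lie in the same orbit;
\item the remaining points over which the cover is ramified.
\end{enumerate}
Let $n$ be the number of the first kind, and $t$ the total number. When $N=1$, only the first kind occurs. If the local monodromy at the $i$th special point has order $o_i$, the Riemann--Hurwitz formula gives
\[
\frac sN=2h-2+n+\#\{\text{second kind}\}+\sum_{\text{third kind}}\Bigl(1-\frac1{o_i}\Bigr).
\]
This is at least $2h-2+t/2$. It is also at least $1/42$, being minus the Euler characteristic of a hyperbolic orbifold. Therefore
\begin{equation}\label{eq:RH}
2h-2+n\leq s/N,\qquad N(h+t)\leq170\,s.
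\end{equation}
Take the pieces as vertices, and the orbits of nodes of the first kind as edges. We obtain a weighted graph $G$ of total weight $2g-2$. If $\varphi$ is not the identity, some piece has $N\geq2$.

The \emph{type} of a piece consists of $N$, $h$ and an ordered list of its special points, with the kind and local monodromy $a_i\in\mathbb Z/N$ of each. The covers of a given type are compactified by the stack $\HH$ of $N$th roots of $\OO(-\sum a_iP_i)$. For $N=1$ this is $\Mb_{h,n}$.

Over the boundary of $\HH$ the piece becomes an admissible cover, which we stabilise. The only unstable components are rational bridges, which doubly cover a tail carrying two special points of the third kind. Contracting them changes neither $\pi_*\omega$, nor $\pi_*\omega^2$ twisted by the marked points, nor the cotangent lines at the marked points. On $\HH$ put
\[
\alpha=e^{m\lambda}\QQ(\Omega).
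\]
Here $\lambda$ and $\Omega$ are the sums, over the components of the stabilised piece, of the corresponding objects on their moduli spaces.

Each orbit of nodes, of length $\ell$, also has a \emph{node factor} $(1-\zeta^{-1}e^{-\ell x})^{-1}$. Here $x$ is the sum of the Chern classes of the cotangent lines at the two branches.

\begin{lem}\label{lem:reduction}
We have
\[
|T_g|\leq\sum_G\frac1{|\Aut G|}\sum_{\mathrm{types}}\frac{\prod_e\ell_e}{\prod_v(t_v-n_v)!}\sum_Z\Bigl|\int_Z\prod_v\alpha_v\prod(\text{node factors})\Bigr|.
\]
The second sum assigns to the vertices of $G$ types compatible with the description above, at least one with $N\geq2$. The first $n_v$ special points of each type are indexed by the half-edges at $v$. The third sum is over the connected components $Z$ of $\prod_v\HH_v$.
\end{lem}

\begin{proof}
To glue the pieces we choose, for each edge $e$, an equivariant bijection between two orbits of length $\ell_e$. There are $\ell_e$ choices. An orbit of the second kind is glued in only one way. So the gluings that produce a connected curve form a finite \'etale cover of $\prod\HH_v$, of degree at most $\prod\ell_e$ over each component.

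These covers map onto the components of $I\Mb_g$ whose graph is $G$. A general point arises once for each identification of its graph with $G$ and each ordering of the special points of the second and third kinds. The total degree is therefore $|\Aut G|\prod(t_v-n_v)!$.

Finally, the pullback of $\Omega$ is an equivariant extension of the cotangent bundles of the pieces by the conormal lines of the nodes. By multiplicativity and \eqref{eq:induced}, the integrand is as stated, up to the factor $\varepsilon$.
\end{proof}

\subsection{Node factors}

Below, $\psi$-classes are taken on the quotient curves. The cotangent line above the $i$th special point then has class $\psi_i/o_i$.

\begin{lem}\label{lem:nodes}
The node factor of an edge joining pieces of orders $N$ and $N'$ is a series $\sum c_{ab}\psi^a\psi'^b$ with
\[
\sum_{a,b}|c_{ab}|\frac{(1+\eta)^{a+b}}{a!\,b!}\leq e^{C(N+N')}.
\]
The node factor of an orbit of the second kind, on a piece of order $N$, is a series $\sum c_a\psi^a$ with $\sum|c_a|/a!\leq e^{CN}$.
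\end{lem}

\begin{proof}
For an edge, $\ell=N/o=N'/o'$ and $x=\psi/o+\psi'/o'$. Also $\zeta$ is a nontrivial $(oo')$th root of unity, so $|1-\zeta|\geq4/(oo')$. Regard $\psi$ and $\psi'$ as complex variables with $|\psi|\leq1/(2N')$ and $|\psi'|\leq1/(2N)$. Then $|\ell x|\leq1/(oo')$, so the node factor is holomorphic and bounded by $oo'$. Cauchy's estimates give $|c_{ab}|\leq NN'(2N')^a(2N)^b$, which proves the first claim.

For an orbit of the second kind, $2\ell=N/o$ and $x=2\psi/o$, and $\zeta$ is a nontrivial $o$th root of unity. The same argument on the disc $|\psi|\leq1/N$ gives $|c_a|\leq N^{a+1}$.
\end{proof}

\subsection{Integrals over spaces of cyclic covers}

Let $\iota$ now denote the normalisation map of the boundary of $\HH$.

\begin{defn}
Let $R\geq1$. A class on $\HH$ is \emph{$R$-tame} if it has the form $\exp(\sum_{k\geq1}\beta_k)$, where
\[
\beta_k=b_k\kappa_k+\sum_ib_{k,i}\psi_i^k+N\iota_*\sum_{a+b=k-1}b'_{ab}\psi^a\psi'^b,
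\]
and all the coefficients of $\beta_k$ have absolute value at most $k!\,R^k$. The $b'_{ab}$ may be locally constant functions on the normalised boundary.
\end{defn}

\begin{lem}\label{lem:tame}
If $\beta$ is $R$-tame, then, summing over the connected components $Z$ of $\HH$,
\[
\sum_Z\Bigl|\int_Z\beta\prod\psi_i^{a_i}\Bigr|\leq\frac{N^{2h}(CR)^{3h+t}(2h+t)!}{\prod a_i!}.
\]
\end{lem}

\begin{proof}
Expand $\beta$ over the strata of $\HH$, as in \eqref{eq:exp}. The normal bundle of a boundary branch has class $-(\psi+\psi')/N$, so each stratum appears with a factor $N^E$. Counted with this multiplicity, the strata over a stable graph $\Gamma$ have total degree $N^{2h-1}$. Integrals of monomials in $\kappa$- and $\psi$-classes are non-negative, since these classes are obtained from nef line bundles on fibre powers of the universal curve. So it suffices to bound the coefficients in absolute value, and then to integrate over the strata of $\Mb_{h,t}$.

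Over all compositions of $k$ we have $\sum k_1!\cdots k_j!\leq2^kk!$. Hence the coefficient of $\psi^k$ at a leg is at most $(CR)^kk!$, and that of $\psi^a\psi'^b$ at an edge is at most $(CR)^{a+b+1}a!\,b!$. At a vertex, the ordered monomial $\kappa_{k_1}\cdots\kappa_{k_j}$ has coefficient at most $\frac1{j!}\prod k_l!\,R^{k_l}$.

At a vertex of complexity $s_v$, only $j\leq3s_v$ contributes. Pushing $\prod\psi_i^{d_i}\prod\psi_{n+l}^{k_l+1}$ forward along the map that forgets $j$ points gives $\prod\psi_i^{d_i}$ times a sum of $\kappa$-monomials, one of which is $\prod\kappa_{k_l}$ \cite{AC}. So by \eqref{eq:psi},
\[
\frac{\prod d_i!\prod k_l!}{j!}\int\prod\psi_i^{d_i}\prod\kappa_{k_l}\leq C^{s_v+j}\frac{(s_v+j)!}{j!}\leq C^{s_v}s_v!.
\]
The extra factors $a_i!$ are absorbed here, since $a_i!\,k!\leq(a_i+k)!$.

For each $\Gamma$ there are at most $C^{3h+t}$ monomials of the correct degree. In each of them the powers of $CR$ have total exponent at most $3h-3+t$. Summing over $\Gamma$ by lemma \ref{lem:crude} completes the proof.
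\end{proof}

\begin{prop}\label{prop:piece}
For a piece of order $N\geq2$,
\[
\sum_Z\Bigl|\int_Z\alpha\prod\psi_i^{a_i}\Bigr|\leq\frac{C^{N(h+t)}(2h+t)!}{\prod a_i!}.
\]
\end{prop}

\begin{proof}
We show that $\alpha$ is a $CN^2$-tame class times a constant of modulus at most $C^{N(h+t)}$. The result then follows from lemma \ref{lem:tame}. By \eqref{eq:residue}, there are three factors to consider.

\emph{The factor $\QQ(\Omega^{\log})$.} The bundle $\Omega^{\log}$ consists of the quadratic differentials on the piece with at most simple poles at the marked points. Above the $i$th special point, these are spanned locally by the $z^u(dz/z)^2$. Here $u\geq1$ for the first two kinds of special point, and $u\geq2$ for the third kind. In each eigenspace the least admissible $u$ satisfies $0<u/o_i\leq\frac32$.

So each of the $N$ eigenbundles equals $R\pi_*L$ for an $N$th root $L$ of $\omega_{\log}^{2N}(-\sum a'_iP_i)$, with $0\leq a'_i\leq2N$. Its rank is at most $3h+2t$. Its Chern character is given by \eqref{eq:Chiodo}, with the Bernoulli polynomials evaluated in $[0,2]$. On this interval $|B_{k+1}(x)|\leq C\,(k+1)!$, so all coefficients of $\ch_k$ are bounded by $C$.

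For $\zeta^N=1$, the function $\log(Q_\zeta(x)/Q_\zeta(0))$ is holomorphic and bounded by $C$ on $|x|\leq1/N$. Its $k$th Taylor coefficient is thus at most $CN^k$, and in $\log\QQ$ this coefficient multiplies $k!\ch_k$. Summing over the $N$ eigenbundles, we get a $CN^2$-tame class times a constant. The modulus of the constant is at most
\[
\Bigl(\prod_{j=1}^{N-1}\max\bigl(1,|1-e^{2\pi ij/N}|^{-1}\bigr)\Bigr)^{3h+2t}\leq C^{N(h+t)},
\]
because $|1-e^{2\pi ij/N}|\geq4\min(j,N-j)/N$.

\emph{The boundary factor.} A boundary branch $\Delta$ of $\HH$ corresponds to one orbit of nodes of the stabilised piece, of length $\ell\leq N$. Let $o$ be the order of the local monodromy at the node of the quotient curve. The smoothing parameter of each node in the orbit vanishes along $\Delta'=N\Delta/o$, or along $\Delta'=2N\Delta/o$ if a bridge was contracted.

The residue along a branch is canonical, so $\varphi^\ell$ acts trivially on the corresponding summand $\OO_{\Delta'}$ of the last term of \eqref{eq:residue}. By \eqref{eq:induced}, the orbit contributes $\ell\Delta'/(e^{\ell\Delta'}-1)$ to $\QQ(\Omega)$. Since $\ell\Delta'$ is a multiple of $N\Delta$ by a factor at most $2N$, the boundary factor is $CN$-tame.

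\emph{The factor $e^{m\lambda}$.} We have $\lambda=\ch_1(R\pi_*\omega)$ for the family of pieces. Applying \eqref{eq:Chiodo} to the $N$ eigenspaces shows that $e^{m\lambda}$ is $CN$-tame.
\end{proof}

\subsection{Summing over graphs}

\begin{prop}\label{prop:twisted}
As $g\to\infty$, we have $T_g=O(g^{-1/2}V_g)$.
\end{prop}

\begin{proof}
In lemma \ref{lem:reduction}, expand the node factors in $\psi$-classes. Apply proposition \ref{prop:piece} at the vertices with $N\geq2$, and \eqref{eq:identity} at the vertices with $N=1$. Then sum over the exponents using lemma \ref{lem:nodes}. This costs a factor $e^{CN}$ for each special point on a piece of order $N$, and that factor also accounts for the $\ell_e\leq N$.

Consider a vertex of weight $s$ and valence $n$, with $N\geq2$. By \eqref{eq:RH}, it has at most $C^s$ possible types. Each of them contributes at most
\[
C^{N(h+t)}\frac{(2h+t)!}{(t-n)!}\leq C^s(2h+n)!\leq C^s\bigl(\lfloor s/2\rfloor+2\bigr)!.
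\]
Since $U$ is factorial, the total contribution $W_s$ of this vertex satisfies $W_s\leq C\,2^{-s}U_s$.

At a vertex with $N=1$, the bound \eqref{eq:identity} is itself a sum over stable graphs. Substitute these graphs for their vertices. The result is again a weighted graph of total weight $2g-2$, counted with weight $1/|\Aut|$. It comes with a record of which edges are new and which vertices have $N\geq2$, and there are at most $C^{E+1}$ such records. By \eqref{eq:VU}, each new vertex contributes at most $C^{n_v+1}U_{s_v}$.

By lemma \ref{lem:graphs}, the graphs with at least two vertices contribute $O(g^{-1/2}U_{2g-2})$. If there is only one vertex, it must have $N\geq2$. These graphs contribute at most
\[
\sum_{E\geq0}\frac{C^E}{2^EE!}\,W_{2g-2}=O(4^{-g}U_{2g-2}).
\]
As $U_{2g-2}=V_g$, we are done.
\end{proof}

Theorem \ref{thm:general} now follows from \eqref{eq:split}, lemma \ref{lem:uniform}, and propositions \ref{prop:ratios}, \ref{prop:mainterm} and \ref{prop:twisted}. It implies
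\begin{equation}\label{eq:growth}
\chi(\Mb_g,K\otimes\lambda^m)=(2g)!\,(\rho_m+o(1))^{2g}.
\end{equation}
Since $\chi(\Mb_g,\OO)=(-1)^{3g-3}\chi(\Mb_g,K)$, this also proves theorem \ref{thm:main}.

\section{Applications}\label{sec:applications}

For each $(g,n)$, fix a finite surjective map $f\colon Y\to\Mb_{g,n}$ from a smooth projective variety, Galois over the coarse moduli space \cite{BP}. Holomorphic forms on $\Mb_{g,n}$ pull back injectively to invariant forms on $Y$.

\subsection{Holomorphic forms and zero-cycles}

\begin{proof}[Proof of theorem \ref{thm:forms}]
By Serre duality and Hodge symmetry,
\[
\chi(\Mb_g,K)=\sum_p(-1)^{3g-3-p}h^{p,0}(\Mb_g).
\]
Discard the negative terms, note that $h^{0,0}=1$, and apply \eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:cycles}]
Nonzero forms pull back to nonzero forms under the forgetful maps. So theorem \ref{thm:forms} provides forms for all $n$ once $g$ is large. For each remaining genus, it suffices to find one value of $n$. For $g=1$ we may take $n=11$, using the cusp form of weight $12$.

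Let $g\geq2$, and let $\mathbb E$ be the Hodge bundle. The map $\pi\colon\Mb_{g,n+1}\to\Mb_{g,n}$ is the universal curve, so the canonical bundle of its source is $\pi^*K\otimes\omega_\pi$. By the projection formula and induction,
\[
H^0(\Mb_{g,n},K)=H^0(\Mb_g,K\otimes\mathbb E^{\otimes n}).
\]
For $n=gj$, the right side contains $H^0(\Mb_g,K\otimes\lambda^j)$. The bundle $\lambda$ is big, and the generic automorphism group acts trivially on $K$ and $\lambda$. So this space is nonzero for some $j$.

The statement about zero-cycles is the criterion of Mumford and Roitman, as used in \cite{PS}. Indeed, the group of rational zero-cycles on $\Mb_{g,n}$ is the invariant part of that of $Y$. If it had finite rank, the decomposition argument of Bloch and Srinivas \cite{BS} would show that the projector onto invariants kills all holomorphic forms of positive degree.
\end{proof}

\subsection{Teichm\"uller modular forms}

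\begin{proof}[Proof of theorem \ref{thm:modular}]
Put $m=k-13\geq1$. Since $K=\lambda^{13}(-2\delta)$ \cite{HM}, we have $\lambda^k(-2\delta)=K\otimes\lambda^m$. The trace map makes $K$ a direct summand of $f_*K_Y$, and $f^*\lambda$ is nef and big. By Kawamata--Viehweg vanishing on $Y$, the higher cohomology of $K\otimes\lambda^m$ is zero. The dimension in question is therefore given by \eqref{eq:growth}.
\end{proof}

\end{document}
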